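\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\p}{\partial}

\begin{document}
\title[Uniqueness in the cube and in cylinders]{Uniqueness for the Lane--Emden equation in the cube and in cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dancer conjectured that the subcritical Lane--Emden equation has only one positive solution in a bounded convex domain. The planar case was settled very recently, while in dimension $N\ge3$ the known results concern the ball or are perturbative. We prove the conjecture, for every subcritical exponent, in the cube of $\R^3$ and in circular cylinders of any dimension. For exponents $p\ge4/3$ we prove it in all rectangular boxes and all products of balls. In each case the solution is non-degenerate. The nodal line arguments of the planar theory are not available here. We replace them by a correlation inequality for the solutions, which allows us to show that a suitably normalized difference of two solutions is monotone.
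\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the Dirichlet problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
-\Delta u+\lambda u=u^p,\quad u>0&\textrm{in }\Omega,\\
u=0&\textrm{on }\p\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$ is a bounded convex domain, $\lambda\ge0$, $p>1$, and $p<\frac{N+2}{N-2}$ if $N\ge3$. Solutions are taken in $C^2(\Omega)\cap C(\overline\Omega)$. For $\lambda=0$, \eqref{eq} is the Lane--Emden equation. It governs the extremals of the embedding $H^1_0(\Omega)\subset L^{p+1}(\Omega)$ and the extinction profiles of fast diffusion. For $\lambda>0$ it describes standing waves of the nonlinear Schr\"odinger equation. A solution always exists by constrained minimization, and the question is whether there are others.

In a ball the method of moving planes reduces \eqref{eq} to an ordinary differential equation, and the answer is classical.

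\medskip
\noindent{\bf Theorem A}. \cite{gnn,kw} {\em If $\Omega$ is a ball, then \eqref{eq} has exactly one solution.}
\medskip

Without convexity there can be many solutions, as Dancer showed in \cite{d}. His conjecture is that for $\lambda=0$ uniqueness holds in every bounded convex domain. In the plane, he proved it for domains which are symmetric and convex in two orthogonal directions (see also \cite{dgp}), and Lin \cite{l} proved the uniqueness of the least energy solution in convex domains. The planar conjecture has now been established by Chen, Luo, Peng, Zhong and Zhou for smooth domains, and by Bartolucci, Cosentino, Dutta and Thizy in general.

\medskip
\noindent{\bf Theorem B}. \cite{bcdt,clpzz} {\em If $\Omega\subset\R^2$ is bounded and convex and $\lambda=0$, then \eqref{eq} has exactly one solution.}
\medskip

For $N\ge3$ the conjecture is open, see \cite[Remark 1.2]{clpzz}. Apart from Theorem A, the results that we have found in the literature are perturbative. They require $p$ to be close to $1$ \cite{l,dgp}, or $p$ to be close to $\frac{N+2}{N-2}$ \cite{g}, or $\Omega$ to be close to a ball \cite{z}. For the logarithmic equation which arises as $p\to1$ we refer to \cite{log}. Even the simplest symmetric domains are not covered. The reason is that the argument of \cite{d,dgp} rests on the topology of nodal lines, which has no counterpart for nodal surfaces.

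From now on we assume that $N\ge3$ and
\begin{equation}\label{prod}
\Omega=B_1\times\cdots\times B_k,\qquad B_i=\{x_i\in\R^{n_i}:|x_i|<R_i\},\qquad n_1+\cdots+n_k=N.
\end{equation}
Rectangular boxes correspond to $n_1=\cdots=n_k=1$, and circular cylinders to $k=2$, $n_1=1$.

\begin{definition}
Let $u$ solve \eqref{eq}, and let $L_u=-\Delta+\lambda-pu^{p-1}$. We call $u$ non-degenerate if $0$ is not a Dirichlet eigenvalue of $L_u$. The Morse index of $u$ is the number of negative Dirichlet eigenvalues of $L_u$.
\end{definition}

Our result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be given by \eqref{prod}, $\lambda\ge0$ and $1<p<\frac{N+2}{N-2}$. Suppose that one of the following conditions holds:
\begin{enumerate}
\item[(i)] $\Omega$ is a circular cylinder;
\item[(ii)] $\Omega$ is a cube in $\R^3$ and $\lambda=0$;
\item[(iii)] $p\ge\frac43$.
\end{enumerate}
Then \eqref{eq} has exactly one solution. It is non-degenerate and has Morse index one.
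\end{theorem}

Thus Dancer's conjecture holds in the whole subcritical range for the three-dimensional cube, and for cylinders of any height in any dimension. In an arbitrary box of $\R^3$ it holds for $\frac43\le p<5$. We do not settle the conjecture for general convex domains. For the products not listed in (i) and (ii), the exponents $1<p<\frac43$ also remain open, and for $N\ge14$ these are all the subcritical ones.

The proof compares two solutions $u$ and $v$ through the normalized difference
\[
\zeta_\mu(x)=\frac{u(x)-\mu^{2/(p-1)}v(\mu x)}{\varphi(\mu x)},\qquad 0<\mu<1,
\]
where $\varphi$ is the first eigenfunction of $L_v$. By continuity in $\mu$ we show that $\zeta_\mu$ decreases in each $|x_i|$. Uniqueness follows as $\mu\to1$. Non-degeneracy follows by differentiating at $\mu=1$ and pairing with a second eigenfunction in a Pohozaev-type identity, as Lin did in the plane \cite{l}.

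For the continuity argument we need the derivatives of $\zeta_\mu$ to satisfy a cooperative system. This is the case if $v^{p-1}$ is supermodular, and the main difficulty is to prove this property for an arbitrary solution when $p<2$. Conditions (i)--(iii) are used only at this point. Several of our tools come from the theory of correlation inequalities: the four functions theorem \cite{ad,kr}, Ginibre's duplication of variables \cite{gi}, and the idea of Brascamp and Lieb \cite{bl} of carrying a pointwise inequality through a product formula.

Section \ref{sec_pre} collects the facts on symmetry and on correlation inequalities that we need. In Section \ref{sec_uni} we prove the supermodularity of $u^{p-1}$, then study $\zeta_\mu$, and finally prove Theorem \ref{main}.

\section{Preliminary}\label{sec_pre}
We write $q=p-1$, $r_i=|x_i|$ and $r=(r_1,\dots,r_k)$. A function is called \emph{symmetric} if it depends only on $r$, and we regard it as a function of $x$ or of $r$ as convenient. The words \emph{increasing} and \emph{decreasing} refer to each $r_i$ and are meant in the weak sense.

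A smooth symmetric function is a smooth function of $r_1^2,\dots,r_k^2$. Hence the operators $D_i=r_i^{-1}\p_{r_i}$ preserve the class of such functions, and on this class
\[
\Delta f=\sum_j(r_j^2D_j^2f+n_jD_jf),\qquad \nabla f\cdot\nabla g=\sum_jr_j^2D_jf\,D_jg,\qquad D_i\Delta=(\Delta+2D_i)D_i.
\]
Note that $\Delta+2D_i$ is the Laplacian of the product \eqref{prod} in which $n_i$ is replaced by $n_i+2$. So it obeys the strong maximum principle, also at points where $r_i=0$.

Let $r\wedge r'$ and $r\vee r'$ be the componentwise minimum and maximum. A symmetric function $f$ is \emph{supermodular} if
\[
f(r)+f(r')\le f(r\wedge r')+f(r\vee r')\quad\textrm{for all }r,r'.
\]
For smooth $f$ this is equivalent to $D_iD_jf\ge0$ for all $i\ne j$. Comparing increments, we see that
\begin{equation}\label{comp}
\begin{array}{c}
\textrm{if $f$ is decreasing and supermodular, and $\Psi$ is increasing and convex,}\\
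\textrm{then $\Psi(f)$ is decreasing and supermodular.}
\end{array}
\end{equation}
For nonnegative symmetric functions we write $f\preceq g$ if
\[
f(r)g(r')\le f(r\wedge r')g(r\vee r')\quad\textrm{for all }r,r',
\]
and we call $f$ \emph{log-supermodular} if $f\preceq f$. If $g>0$, then $f\preceq g$ implies that $f/g$ is decreasing. The converse holds when $g$ is log-supermodular, in particular when $g=\prod_ig_i(r_i)$.

\begin{lemma}\label{smp}
Let $\varphi>0$ and $\zeta$ be smooth symmetric functions in $\Omega$, with $\varphi$ log-supermodular and $\zeta$ decreasing. Suppose that
\[
\Delta\zeta+2\nabla\ln\varphi\cdot\nabla\zeta+H(x,\zeta)=0\quad\textrm{in }\Omega,
\]
where $H(x,s)$ is symmetric in $x$ and smooth near the graph of $\zeta$. Suppose also that $D_iH\le0$ on this graph, the derivative being taken with $s$ fixed. Then either $D_i\zeta<0$ in $\Omega$, or $D_i\zeta\equiv0$ and $D_iH\equiv0$ on the graph.
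\end{lemma}
\begin{proof}
Applying $D_i$ to the equation, we find that $\eta=D_i\zeta\le0$ satisfies
\[
(\Delta+2D_i)\eta+2\nabla\ln\varphi\cdot\nabla\eta+c\,\eta=-D_iH-2\sum_{j\ne i}r_j^2(D_iD_j\ln\varphi)D_j\zeta,
\]
where $c=2r_i^2D_i^2\ln\varphi+4D_i\ln\varphi+\p_sH$ is locally bounded. Every term on the right is nonnegative, so the strong maximum principle gives the claim.
\end{proof}

Let $u$ be a solution of \eqref{eq}. It is smooth in $\Omega$ and $C^1$ up to the smooth part of $\p\Omega$. Since $\Omega$ is convex, $u$ and the eigenfunctions of $L_u$ belong to $H^2(\Omega)\cap H^1_0(\Omega)$, see \cite[Theorem 3.2.1.2]{gr}. We use the moving plane theorem in the following form.

\medskip
\noindent{\bf Theorem C}. \cite[Theorem 1.3]{bn} {\em Let $D$ be a bounded domain which is convex in the direction $\omega$ and symmetric about $\{x\cdot\omega=0\}$. Let $f$ be Lipschitz, and let $u\in C^2(D)\cap C(\overline D)$ be a positive solution of $-\Delta u=f(u)$ vanishing on $\p D$. Then $u$ is symmetric about this hyperplane, and $\p_\omega u<0$ in $D\cap\{x\cdot\omega>0\}$.}
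\medskip

Theorem C applies to every unit vector $\omega$ lying in one of the factors $\R^{n_i}$. Therefore every solution of \eqref{eq} is symmetric and decreasing. For such $\omega$ we set $\Omega_\omega=\Omega\cap\{x\cdot\omega>0\}$, and we define
\[
Q(\xi)=\int_\Omega|\nabla\xi|^2+(\lambda-pu^q)\xi^2.
\]
The next lemma is well known for smooth domains, see \cite{dgp}.

\begin{lemma}\label{half}
$Q(\xi)>0$ for all $\xi\in H^1_0(\Omega_\omega)\setminus\{0\}$.
\end{lemma}
\begin{proof}
The function $h=-\p_\omega u$ is positive in $\Omega_\omega$ and $L_uh=0$. Hence $Q(\xi)=\int h^2|\nabla(\xi/h)|^2$ for $\xi\in C_c^\infty(\Omega_\omega)$. By Fatou's lemma, $Q(\xi)\ge\int h^2|\nabla(\xi/h)|^2$ for $\xi\in H^1_0(\Omega_\omega)$. So $Q(\xi)\le0$ forces $\xi$ to be a multiple of $h$. By Hopf's lemma the trace of $h$ is not zero, and thus $\xi=0$.
\end{proof}

Next we recall the four functions theorem.

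\medskip
\noindent{\bf Theorem D}. \cite{ad}, \cite[Theorem 2.1]{kr} {\em Consider a product of real intervals with a $\sigma$-finite product measure. If nonnegative measurable functions satisfy $f_1(r)f_2(r')\le f_3(r\wedge r')f_4(r\vee r')$ for all $r,r'$, then $\int f_1\int f_2\le\int f_3\int f_4$.}
\medskip

Let $f_1\preceq f_2$ be positive and integrable, and let $g$ be bounded and increasing. After adding a constant to $g$, we can apply Theorem D to $gf_1,f_2,f_1,gf_2$. This gives Holley's inequality
\begin{equation}\label{holley}
\frac{\int gf_1}{\int f_1}\le\frac{\int gf_2}{\int f_2}.
\end{equation}

Let $\Gamma_\tau$ be the heat semigroup of $\R^N$. For $c\in C(\overline\Omega)$, let $e^{\tau(\Delta+c)}$ be the Dirichlet semigroup in $\Omega$. Functions on $\Omega$ are extended by zero. For bounded Borel $f$ we have, pointwise,
\begin{equation}\label{fk}
e^{\tau(\Delta+c)}f=\lim_{m\to\infty}\big(1_\Omega\,e^{\tau c/m}\,\Gamma_{\tau/m}\big)^mf.
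\end{equation}
This follows from the Feynman--Kac formula and dominated convergence, because a Brownian path which reaches the boundary of a convex domain almost surely leaves its closure immediately. The next lemma holds for every $N\ge1$.

\begin{lemma}\label{lattice}
(i) $\Gamma_\tau$ preserves the relation $\preceq$ between bounded functions on $\R^N$. It also preserves the class of bounded nonnegative decreasing functions.

(ii) Let $c_1,c_2\in C(\overline\Omega)$ be symmetric and satisfy
\begin{equation}\label{pot}
c_1(r)+c_2(r')\le c_1(r\wedge r')+c_2(r\vee r').
\end{equation}
If $f_1\preceq f_2$ are bounded, then $e^{\tau(\Delta+c_1)}f_1\preceq e^{\tau(\Delta+c_2)}f_2$. Moreover, the positive first Dirichlet eigenfunctions $\varphi_j$ of $-\Delta-c_j$ satisfy $\varphi_1\preceq\varphi_2$.
\end{lemma}
\begin{proof}
(i) On symmetric functions, $\Gamma_\tau$ has the kernel $K(r,\rho)=\prod_iK_i(r_i,\rho_i)$ with respect to the measure $\prod_i\rho_i^{n_i-1}d\rho_i$, where
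\[
K_i(s,t)=(4\pi\tau)^{-n_i/2}e^{-(s^2+t^2)/(4\tau)}\int_{\mathbb S^{n_i-1}}e^{st\,\omega_1/(2\tau)}d\omega.
\]
The last integral is a power series in $st$ with nonnegative coefficients, so its logarithm is a convex function of $\ln s+\ln t$. It follows that
\[
K(r,\rho)K(r',\rho')\le K(r\wedge r',\rho\wedge\rho')K(r\vee r',\rho\vee\rho').
\]
The first claim is now Theorem D in the variable $\rho$. The second claim follows since $f$ is decreasing if and only if $f\preceq1$.

(ii) By \eqref{pot} and the product form of $\Omega$, multiplication by the pair $(1_\Omega e^{\tau c_1},1_\Omega e^{\tau c_2})$ preserves $\preceq$. So (i) and \eqref{fk} give the first claim. For the second we take $f_1=f_2=1_\Omega$, normalize, and let $\tau\to\infty$.
\end{proof}

Condition \eqref{pot} holds whenever $c_2$ is supermodular and $c_1-c_2$ is decreasing. Let $\Phi=\prod_i\Phi_i(r_i)>0$ be the first Dirichlet eigenfunction of $-\Delta$ in $\Omega$, with eigenvalue $\lambda_1=\sum_i\lambda_1(B_i)$. Integrating the radial equation of the decreasing function $\Phi_i$, we get $D_i\Phi_i\le-\lambda_1(B_i)\Phi_i/n_i$. Since $u$ is the first eigenfunction of $-\Delta-u^q$, Lemma \ref{lattice} with $c_1=u^q$ and $c_2=0$ shows that $u/\Phi$ is decreasing. Hence there is $\varepsilon_0>0$ such that
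\begin{equation}\label{slope}
D_iu\le-\varepsilon_0u\quad\textrm{in }\Omega,\qquad i=1,\dots,k.
\end{equation}

Finally, we recall that for fixed time the Dirichlet heat kernel of a ball is bounded above and below by positive multiples of $\Phi_i(x_i)\Phi_i(y_i)$, see \cite{ds}. The corresponding bounds in $\Omega$ follow by taking products. In particular every eigenfunction of $L_u$ is $O(\Phi)$, and the first one is comparable with $\Phi$.

\section{Uniqueness of the positive solutions in products of balls}\label{sec_uni}
The first four lemmas show that $u^q$ is supermodular under the assumptions of Theorem \ref{main}. Throughout, $u$ is an arbitrary solution of \eqref{eq}.

\begin{lemma}\label{super}
For every $p>1$, the function $u$ is supermodular.
\end{lemma}
\begin{proof}
Let $i\ne j$, and take unit vectors $\omega\in\R^{n_i}$, $\omega'\in\R^{n_j}$ and numbers $\alpha,\beta>0$. Let $P$ and $P'$ be the reflections in $\{x\cdot\omega=\alpha\}$ and $\{x\cdot\omega'=\beta\}$. In $\Sigma=\{x\in\Omega:x\cdot\omega>\alpha,\ x\cdot\omega'>\beta\}$ we set
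\[
a=u(PP'x),\quad b=u(x),\quad c=u(P'x),\quad d=u(Px),\quad w=c+d-a-b.
\]
On $\Sigma$ the reflections decrease $r_i$ and $r_j$ respectively, so $b\le c\le a$ and $b\le d\le a$.

We check that $w\le0$ on $\p\Sigma$. On the two hyperplanes, $w=0$. If $r_i=R_i$, then $b=c=0$ and $w=d-a\le0$. The case $r_j=R_j$ is the same. On the remaining faces all four terms vanish. Hence $w^+\in H^1_0(\Sigma)$.

At a point where $w>0$, the number $\tilde b=c+d-a$ lies in $(b,c]$, and $c^p+d^p\le a^p+\tilde b^p$ by convexity. Therefore
\[
-\Delta w+\lambda w=c^p+d^p-a^p-b^p\le\tilde b^p-b^p\le pc^qw.
\]
We multiply by $w^+$, integrate, and change variables by $P'$. This gives $Q(w^+\circ P')\le0$. Since $P'\Sigma\subset\Omega_\omega$, Lemma \ref{half} yields $w\le0$.

The function $-w$ is a mixed second difference of $u$. Letting its steps tend to zero, we get
\[
(x\cdot\omega)(x\cdot\omega')D_iD_ju=\p_\omega\p_{\omega'}u\ge0
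\]
wherever $x\cdot\omega>0$ and $x\cdot\omega'>0$. This proves Lemma \ref{super}.
\end{proof}

If $p\ge2$, Lemma \ref{super} and \eqref{comp} already show that $u^q$ is supermodular. For $p<2$ we shall prove the stronger statement that $u$ is log-supermodular. We begin with cylinders.

\begin{lemma}\label{cyl}
If $k=2$ and $n_1=1$, then $u$ is log-supermodular for every $p>1$.
\end{lemma}
\begin{proof}
In $\Sigma=\{(x,y)\in\Omega\times\Omega:|y_1|<x_1,\ |x_2|<|y_2|\}\subset\R^{2N}$ we set
\[
a=u(y_1,x_2),\quad b=u(x_1,y_2),\quad c=u(x),\quad d=u(y),\quad w=cd-ab.
\]
We have to show that $w\le0$. Again $b\le c\le a$ and $b\le d\le a$. Moreover $w$ vanishes if $|y_1|=x_1$, $|x_2|=|y_2|$, $x_1=R_1$ or $|y_2|=R_2$. Thus $w^+\in H^1_0(\Sigma)$. From \eqref{eq},
\begin{equation}\label{weq}
(-\Delta_x-\Delta_y+2\lambda)w=(c^q+d^q)w+(c^q+d^q-a^q-b^q)ab.
\end{equation}
At a point where $w>0$, the number $\tilde b=cd/a$ lies in $(b,c]$. The inequality $(a^q-c^q)(a^q-d^q)\ge0$ reads $c^q+d^q\le a^q+\tilde b^q$. So the last term of \eqref{weq} is at most
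\[
ab(\tilde b^q-b^q)\le q\tilde b^q\,ab\ln(\tilde b/b)\le q\tilde b^q\,a(\tilde b-b)\le qc^qw.
\]
We extend $w^+$ by zero outside $\Sigma$ and use it as a test function. The result is
\[
\int_\Omega Q\big(w^+(\cdot,y)\big)\,dy+\int_\Omega\int_\Omega\Big(|\nabla_yw^+|^2+(\lambda-u(y)^q)(w^+)^2\Big)dy\,dx\le0.
\]
The second term is nonnegative, since the first eigenvalue of $-\Delta+\lambda-u^q$ is zero. For almost every $y$ we have $w^+(\cdot,y)\in H^1_0(\Omega\cap\{x_1>0\})$. Hence $w^+=0$ by Lemma \ref{half}.
\end{proof}

For general products we first show that $u+t$ is log-supermodular for a large constant $t$, and then remove the added term by means of the parabolic flow. Let
\begin{equation}\label{gamma}
\gamma_p=p(1-2q)-2q\sqrt{pq}.
\end{equation}
Since $4q^3-p(1-2q)^2=3q-1$, we have $\gamma_p\le0$ for $p\ge\frac43$.

\begin{lemma}\label{logsuper}
Let $1<p\le2$, and suppose that $\gamma_p\|u\|_\infty^q<\lambda+\lambda_1$. Then $u$ is log-supermodular.
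\end{lemma}
\begin{proof}
For $\theta\in(q,pq)$ and $\rho>0$, let
\[
E(\rho)=p+q\rho-\theta\frac{(1+\rho)^2}{\rho}=p-2\theta-(\theta-q)\rho-\frac\theta\rho.
\]
Then $\sup E=p-2\theta-2\sqrt{\theta(\theta-q)}$, which tends to $\gamma_p$ as $\theta\to pq$. So we can fix $\theta$, a number $M>\|u\|_\infty$ and a number $\Theta_0\in[0,\lambda+\lambda_1)$ such that
\begin{equation}\label{E1}
s^qE(\rho)\le\Theta_0\qquad\textrm{for }0<s\le M,\ \rho>0.
\end{equation}
Set $t_*=2pM/\theta$ and $\kappa=\theta M^{q-1}/2$. Since $E(\rho)\le p-\theta/\rho$ and $q\le1$, we also have
\begin{equation}\label{E2}
s^qE(s/t)\le s^{q-1}(ps-\theta t)\le-\kappa t\qquad\textrm{for }0<s\le M,\ t\ge t_*.
\end{equation}

Let $\sigma=\prod_i\sigma_i(r_i)$ be positive, bounded and decreasing in $\Omega$. We denote by $\C(\sigma)$ the set of bounded symmetric functions $f\ge0$ on $\Omega$ such that
\[
f/\sigma\ \textrm{is decreasing}\quad\textrm{and}\quad f+\sigma\ \textrm{is log-supermodular}.
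\]
These two conditions pass to pointwise limits. For constants $0<t\le t'$ we have $\C(t)\subset\C(t')$ by \eqref{comp}. Let $S_\tau=e^{\tau(\Delta-\lambda)}$.

\medskip
\noindent\emph{Step 1. If $f\in\C(\sigma)$, then $S_\tau f\in\C(S_\tau\sigma)$. If $\sigma=t$ is constant, then also $S_\tau f\in\C(t)$.}

The function $S_\tau\sigma$ is again a positive product, and it is decreasing by \eqref{fk} and Lemma \ref{lattice}-(i). The first claim follows from Lemma \ref{lattice}-(ii), applied to $f\preceq\sigma$ and to $f+\sigma\preceq f+\sigma$.

For the second claim, we observe that if $f\in\C(t)$ is extended by zero, then $f+t$ is log-supermodular on all of $\R^N$. Indeed, if $r\vee r'$ lies outside $\Omega$, then so does one of $r,r'$, say $r$. The required inequality is then $t(f(r')+t)\le(f(r\wedge r')+t)t$, and it holds because $f$ is decreasing. Since $\Gamma_\tau(f+t)=\Gamma_\tau f+t$, Lemma \ref{lattice}-(i) shows that $1_\Omega\Gamma_\tau$ preserves $\C(t)$. By \eqref{fk}, $S_\tau f\in\C(e^{-\lambda\tau}t)\subset\C(t)$.

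\medskip
\noindent\emph{Step 2. Let $K>0$ and $\Theta\ge-K$. Suppose that $f\in\C(\sigma)$, that $f$ and $\sigma$ are smooth, that $0<f\le M$, and that $f^qE(f/\sigma)\le\Theta$ in $\Omega$. If $\tau>0$ is small, depending only on $p,\theta,M,K$, then}
\[
f+\tau f^p\in\C\big((1+\tau\Theta)\sigma\big).
\]

The quotient $(f+\tau f^p)/\sigma$ is clearly decreasing. Put $\rho=f/\sigma$, $\beta=\tau\sigma^q$ and
\[
F=\rho+\beta\rho^p+1+\tau\Theta.
\]
We must show that $\ln F$ is supermodular. We regard it as a function $\Psi(\ell,m)$ of $\ell=\ln(1+\rho)$ and $m=\ln\beta$. Both $\ell$ and $m$ are decreasing, and $D_iD_j\ell\ge0=D_iD_jm$ for $i\ne j$. By the chain rule it suffices to check that $\Psi_\ell$, $\Psi_{\ell\ell}$, $\Psi_{\ell m}$ and $\Psi_{mm}$ are nonnegative.

The function $\Psi_m=\beta\rho^p/F$ increases with $\beta$ and with $\rho$, and $\Psi_\ell=(1+\rho)F_\rho/F>0$. It remains to consider $\Psi_{\ell\ell}\ge0$, which is equivalent to
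\[
(1+\rho)FF_{\rho\rho}\ge F_\rho\big[(1+\rho)F_\rho-F\big].
\]
Here
\[
F_\rho=1+\tau pf^q,\qquad F_{\rho\rho}=\frac{\tau pqf^q}{\rho},\qquad(1+\rho)F_\rho-F=\tau\big[f^q(p+q\rho)-\Theta\big].
\]
So the condition becomes
\begin{equation}\label{cond}
\frac{pqF}{(1+\rho)F_\rho}\cdot\frac{(1+\rho)^2}{\rho}f^q\ge f^q(p+q\rho)-\Theta.
\end{equation}
The first fraction is at least $pq(1-\tau K)/(1+\tau pM^q)$, which exceeds $\theta$ for small $\tau$. Hence \eqref{cond} follows from $f^qE(\rho)\le\Theta$.

\medskip
\noindent\emph{Step 3. An approximation scheme.}

Fix $T>0$, and let $\tau=T/n$ with $n\in\mathbb N$. Given a smooth positive function $f_0$ with $\|f_0-u\|_\infty\le\delta$, we define
\[
f_{l+1}=S_\tau(f_l+\tau f_l^p),\qquad0\le l<n.
\]
All $f_l$ are smooth and positive in $\Omega$. We have $u=S_\tau u+\int_0^\tau S_su^p\,ds$, and $S_s$ is strongly continuous on the space of continuous functions vanishing on $\p\Omega$. Hence $\|S_\tau(u+\tau u^p)-u\|_\infty=o(\tau)$. As long as $f_l\le M$, it follows that
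\[
\|f_{l+1}-u\|_\infty\le(1+\tau pM^q)\|f_l-u\|_\infty+o(\tau).
\]
Suppose that $e^{pM^qT}\delta<M-\|u\|_\infty$. By induction we get, as $n\to\infty$,
\begin{equation}\label{scheme}
f_l\le M\quad\textrm{and}\quad\|f_l-u\|_\infty\le e^{pM^qT}\delta+o(1)\qquad\textrm{for }0\le l\le n.
\end{equation}

\medskip
\noindent\emph{Step 4. We claim that $u\in\C(t_*)$.}

Take $T=1/(\kappa t_*)$ and a small $\delta>0$. Let $f_0(x)=u(\mu x)+\varepsilon e^{-|x|^2}$, where $\mu<1$ and $\varepsilon>0$ are chosen so that $\|f_0-u\|_\infty\le\delta$. This function is decreasing and smooth on $\overline\Omega$. By Lemma \ref{super}, $D_iD_jf_0$ has a positive lower bound for $i\ne j$. Thus $(f_0+t_0)D_iD_jf_0\ge D_if_0D_jf_0$ for some $t_0\ge t_*$, that is, $f_0\in\C(t_0)$.

Define $t_{l+1}=\max\{t_*,\,t_l-\tau\kappa t_l^2\}$. In view of \eqref{E2}, we can apply Step 2 with $\sigma=t_l$, $\Theta=-\kappa t_l$ and $K=\kappa t_0$. Together with the second part of Step 1, this gives $f_l\in\C(t_l)$ for all $l\le n$ when $n$ is large.

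If $t_n>t_*$, then $1/t_{l+1}\ge1/t_l+\kappa\tau$ for all $l<n$. This gives $1/t_n>\kappa T=1/t_*$, which is impossible. Hence $f_n\in\C(t_*)$. Letting $n\to\infty$ and then $\delta\to0$ in \eqref{scheme}, we obtain the claim.

\medskip
\noindent\emph{Step 5. Conclusion.}

Now we take any $T>0$ and $f_0=u$. By \eqref{E1}, Step 2 applies with $\Theta=\Theta_0$. Together with Step 4 and the first part of Step 1, it gives
\[
f_n\in\C\big(t_*(1+\tau\Theta_0)^nS_T1\big).
\]
Letting $n\to\infty$, we see that $u+t_*e^{\Theta_0T}S_T1$ is log-supermodular. Since $\|S_T1\|_\infty\le Ce^{-(\lambda+\lambda_1)T}$ and $\Theta_0<\lambda+\lambda_1$, Lemma \ref{logsuper} follows as $T\to\infty$.
\end{proof}

In the cube, the assumption of Lemma \ref{logsuper} can be verified for the remaining exponents.

\begin{lemma}\label{cube}
Let $\Omega$ be a cube in $\R^3$, $\lambda=0$ and $1<p\le\frac43$. Then $\gamma_p\|u\|_\infty^q<\lambda_1$.
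\end{lemma}
\begin{proof}
By scaling we may assume that $\Omega=(-\frac\pi2,\frac\pi2)^3$. Then $\Phi=\prod_i\cos x_i$, $\lambda_1=3$ and $\int_\Omega\Phi=8$. Let $y=u(0)^q/3$. Since $\gamma_p\le1-q-2q^2$, it is enough to derive a contradiction from
\begin{equation}\label{contra}
\delta:=1-\frac1y\ge q+2q^2.
\end{equation}

From $\int u^p\Phi=3\int u\Phi$ and Jensen's inequality, we get $\int u\Phi\le8\cdot3^{1/q}$. Let
\[
k_\tau(s)=\frac2\pi\sum_{j\ge0}e^{-(2j+1)^2\tau}\cos\big((2j+1)s\big)
\]
be the Dirichlet heat kernel of $(-\frac\pi2,\frac\pi2)$ with pole at $0$. We apply Lemma \ref{lattice}-(ii) in one dimension to $\frac1{2\varepsilon}1_{\{|s|<\varepsilon\}}\cos s\preceq\cos s$ and let $\varepsilon\to0$. This shows that $k_\tau(s)\le k_\tau(0)\cos s$. Since $u=e^{\tau(\Delta+u^q)}u\le e^{3\tau y}e^{\tau\Delta}u$, it follows that
\[
(3y)^{1/q}=u(0)\le e^{3\tau y}k_\tau(0)^3\int_\Omega u\Phi,
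\]
and thus
\begin{equation}\label{ybound}
\frac{\ln y}{3q}\le\ln\big(2k_\tau(0)\big)+\tau y\qquad\textrm{for all }\tau>0.
\end{equation}

First we use $k_\tau(0)\le(4\pi\tau)^{-1/2}$ with $\tau=\frac1{2y}$. As $y>1$ and $3q\le1$, \eqref{ybound} gives $y\le2e/\pi<\frac74$. In particular,
\[
\delta<\tfrac37\qquad\textrm{and}\qquad y-1=y\delta\le\tfrac74\delta.
\]

Next we use $k_\tau(0)\le\frac2\pi e^{-\tau}/(1-e^{-8\tau})$ with $\tau=\frac25$. We have $\ln\frac4\pi<\frac14$ and $-\ln(1-e^{-16/5})<\frac1{20}$. So \eqref{ybound} yields
\begin{equation}\label{upper}
\frac{\ln y}{3q}\le\frac3{10}+\frac25(y-1)\le\frac3{10}+\frac7{10}\delta.
\end{equation}
On the other hand, \eqref{contra} implies
\[
\frac\delta q\ge\frac{1+\sqrt{1+8\delta}}2\ge1+\frac54\delta,
\]
where the last inequality holds for $\delta\le\frac{12}{25}$. Since $\ln y\ge\delta+\delta^2/2$, we get
\begin{equation}\label{lower}
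\frac{\ln y}{3q}\ge\frac13\Big(1+\frac\delta2\Big)\Big(1+\frac54\delta\Big).
\end{equation}
By \eqref{upper} and \eqref{lower}, $25\delta^2-14\delta+4\le0$. This polynomial has negative discriminant, so we have reached a contradiction.
\end{proof}

We now turn to the comparison of two solutions. Let $v$ be a solution of \eqref{eq} such that $v^q$ is supermodular. Let $\varphi>0$ be the first eigenfunction of $L_v$, with eigenvalue $\nu_1$. Note that $\nu_1<0$, because $L_vv=-qv^p$.

\begin{lemma}\label{phi}
We have $\varphi\preceq\varphi$ and $\varphi\preceq v$. Moreover $D_i(v/\varphi)>0$ in $\Omega$ for every $i$.
\end{lemma}
\begin{proof}
The two relations follow from Lemma \ref{lattice}-(ii) with $c_1=pv^q$, and with $c_2=pv^q$ and $c_2=v^q$ respectively. Hence $\zeta=-v/\varphi$ is decreasing. It solves the equation of Lemma \ref{smp} with $H(x,s)=-(qv^q+\nu_1)s$. By \eqref{slope}, $D_iH<0$ on the graph of $\zeta$. So Lemma \ref{smp} gives $D_i\zeta<0$.
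\end{proof}

For $0<\mu<1$ we define
\[
v_\mu(x)=\mu^{2/q}v(\mu x),\qquad\varphi_\mu(x)=\varphi(\mu x),\qquad\zeta_\mu=\frac{u-v_\mu}{\varphi_\mu}.
\]
The functions $v_\mu$ and $\varphi_\mu$ are smooth and positive on $\overline\Omega$. The case $u=v$ is allowed.

\begin{lemma}\label{slide}
$D_i\zeta_\mu<0$ in $\Omega$ for every $i$ and every $\mu\in(0,1)$.
\end{lemma}
\begin{proof}
Let $A$ be the set of $\mu\in(0,1)$ for which the assertion holds. We start from
\begin{equation}\label{dz}
D_i\zeta_\mu=\frac{D_iu}{\varphi_\mu}+u\,D_i\Big(\frac1{\varphi_\mu}\Big)-D_i\Big(\frac{v_\mu}{\varphi_\mu}\Big).
\end{equation}

As $\mu\to0$, we have $\varphi_\mu\to\varphi(0)$ and $D_i(1/\varphi_\mu)=O(\mu^2)$ uniformly on $\overline\Omega$. By \eqref{slope} and Lemma \ref{phi}, $A$ contains all small $\mu$.

Let $J\subset(0,1)$ be compact. By \eqref{dz} and Lemma \ref{phi}, there are $C,c>0$ such that $D_i\zeta_\mu\le Cu-c$ in $\Omega$ for all $\mu\in J$. Since $u=0$ on $\p\Omega$, there is a compact set $\Omega_J\subset\Omega$ with
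\begin{equation}\label{bdry}
D_i\zeta_\mu<0\quad\textrm{in }\Omega\setminus\Omega_J\qquad\textrm{for all }\mu\in J\textrm{ and all }i.
\end{equation}
As $D_i\zeta_\mu(x)$ is continuous in $(\mu,x)$, it follows that $A$ is open.

Finally, let $\mu\in(0,1)$ lie in the closure of $A$, so that $\zeta_\mu$ is decreasing. The rescaled functions satisfy
\[
-\Delta v_\mu+\mu^2\lambda v_\mu=v_\mu^p,\qquad(-\Delta+\mu^2\lambda-pv_\mu^q)\varphi_\mu=\mu^2\nu_1\varphi_\mu.
\]
Let $\varrho=\varphi_\mu/v_\mu$, and let $h(t)=(1+t)^p-1-pt$ for $t>-1$. A direct computation gives
\[
\Delta\zeta_\mu+2\nabla\ln\varphi_\mu\cdot\nabla\zeta_\mu+H(x,\zeta_\mu)=0,
\]
where
\begin{equation}\label{H}
H(x,s)=v_\mu^q\,\frac{h(s\varrho)}{\varrho}-\frac{\lambda(1-\mu^2)}{\varrho}-\big(\lambda(1-\mu^2)+\mu^2\nu_1\big)s.
\end{equation}
On the graph of $\zeta_\mu$ we have $s\varrho=u/v_\mu-1>-1$, so $H$ is smooth near it. Since $h$ is convex and $h(0)=h'(0)=0$, we have $h\ge0$ and
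\[
\frac{\p}{\p\varrho}\,\frac{h(s\varrho)}{\varrho}=\frac{s\varrho\,h'(s\varrho)-h(s\varrho)}{\varrho^2}\ge0,
\]
whatever the sign of $s$. Both $v_\mu$ and $\varrho$ are decreasing, so \eqref{H} shows that $D_iH\le0$. By Lemma \ref{smp} and \eqref{bdry}, $\mu\in A$. Hence $A=(0,1)$.
\end{proof}

Our last lemma concerns the linearized operator.

\begin{lemma}\label{second}
The second Dirichlet eigenvalue $\nu_2$ of $L_v$ on symmetric functions is positive.
\end{lemma}
\begin{proof}
\emph{Step 1. There is an eigenfunction $\psi$ for $\nu_2$ such that $g=\psi/\varphi$ is increasing.}

The bounded nonnegative increasing functions span a dense subspace of the symmetric functions in $L^2(\varphi^2dx)$. We choose one of them, $g_0$, such that the projection $\psi$ of $g_0\varphi$ on the eigenspace of $\nu_2$ is not zero. Since $\varphi\preceq g_0\varphi$, Lemma \ref{lattice}-(ii) shows that $\varphi^{-1}e^{-\tau L_v}(g_0\varphi)$ is increasing. We subtract its mean with respect to $\varphi^2dx$, multiply by $e^{\nu_2\tau}$, and let $\tau\to\infty$. The limit is $g$. It is smooth, bounded, increasing and nonconstant, and $\int_\Omega g\varphi^2=0$.

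\medskip
\noindent\emph{Step 2. A Pohozaev-type identity.}

Let
\[
z=x\cdot\nabla v+\frac2qv=\lim_{\mu\to1}\frac{v-v_\mu}{1-\mu}.
\]
Then $z\in H^1(\Omega)$ and $L_vz=-2\lambda v$. On the face $F_i=\p\Omega\cap\{r_i=R_i\}$ we have $z=R_i\p_{r_i}v$. Green's formula gives
\begin{equation}\label{poh}
\nu_2\int_\Omega z\psi=-2\lambda\int_\Omega v\psi-\sum_{i=1}^kR_i\int_{F_i}\p_{r_i}v\,\p_{r_i}\psi.
\end{equation}

If $\eta$ is bounded, positive and increasing, then $\varphi^2\preceq\eta\varphi^2$, and \eqref{holley} yields $\int g\eta\varphi^2\ge0$. By adding constants and truncating, this extends to every increasing $\eta\in L^2(\varphi^2dx)$. The function $v/\varphi$ is increasing by Lemma \ref{phi}. So is $-z/\varphi$, by Lemma \ref{slide} with $u=v$. Therefore
\begin{equation}\label{signs}
\int_\Omega v\psi\ge0\qquad\textrm{and}\qquad\int_\Omega z\psi\le0.
\end{equation}

\medskip
\noindent\emph{Step 3. The boundary terms.}

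Fix $i$. For $0<s<R_i$, let $\langle\cdot\rangle_s$ denote the integral over $\prod_{j\ne i}B_j$ at $r_i=s$, and let
\[
m_i(s)=\frac{\langle g\varphi^2\rangle_s}{\langle\varphi^2\rangle_s}.
\]
If $s<s'$, then $\varphi^2|_{r_i=s}\preceq\varphi^2|_{r_i=s'}$ as functions of the other variables. By \eqref{holley},
\[
m_i(s)\le\frac{\langle(g|_{r_i=s})\,\varphi^2\rangle_{s'}}{\langle\varphi^2\rangle_{s'}}\le m_i(s').
\]
So $m_i$ is increasing, and it can be constant only if $g$ does not depend on $r_i$. Since $\int g\varphi^2=0$, the function $m_i$ has mean zero with respect to a positive weight. Hence $\bar m_i=\lim_{s\to R_i}m_i(s)\ge0$ for all $i$. As $g$ is nonconstant, $\bar m_i>0$ for at least one $i$.

Using \eqref{holley} once more, with $\varphi^2\preceq v\varphi$, we get $\langle v\psi\rangle_s\ge m_i(s)\langle v\varphi\rangle_s$. We divide by $(R_i-s)^2$ and let $s\to R_i$. For a symmetric $f\in H^2(\Omega)\cap H^1_0(\Omega)$, the map $s\mapsto f|_{r_i=s}$ is $C^1$ up to $s=R_i$ with values in $L^2$, and it vanishes there. It follows that
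\[
\int_{F_i}\p_{r_i}v\,\p_{r_i}\psi\ge\bar m_i\int_{F_i}\p_{r_i}v\,\p_{r_i}\varphi.
\]
The last integral is positive by Hopf's lemma. Thus the right hand side of \eqref{poh} is negative. In view of \eqref{signs}, this forces $\nu_2>0$.
\end{proof}

We can now put the pieces together.

\medskip
\noindent\textbf{Proof of Theorem \ref{main}}

We first note that $u^q$ is supermodular for every solution $u$. If $p\ge2$, this follows from Lemma \ref{super} and \eqref{comp}. If $p<2$, then $u$ is log-supermodular. In case (i) this is Lemma \ref{cyl}. In case (iii) it is Lemma \ref{logsuper}, since $\gamma_p\le0$. For the exponents of case (ii) not covered by (iii), it follows from Lemmas \ref{logsuper} and \ref{cube}. Then \eqref{comp}, applied to $\ln u$, gives the claim.

A solution exists because $p$ is subcritical. Let $u$ and $v$ be two solutions, labelled so that $u(0)\le v(0)$. Letting $\mu\to1$ in Lemma \ref{slide}, we find that $(u-v)/\varphi$ is decreasing. It is nonpositive at the origin, so $u\le v$ in $\Omega$. On the other hand, \eqref{eq} gives
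\[
\int_\Omega uv\,(v^q-u^q)=0.
\]
Hence $u=v$.

Finally, let $\psi$ be an eigenfunction of $L_u$ with a nonpositive eigenvalue. Let $\omega$ be a unit vector in one of the factors $\R^{n_i}$, and let $P$ be the reflection in $\{x\cdot\omega=0\}$. The restriction $\xi$ of $\psi-\psi\circ P$ to $\Omega_\omega$ belongs to $H^1_0(\Omega_\omega)$ and satisfies $Q(\xi)\le0$. By Lemma \ref{half}, $\xi=0$. These reflections generate $O(n_1)\times\cdots\times O(n_k)$, so $\psi$ is symmetric. By Lemma \ref{second}, $\psi$ is a multiple of the first eigenfunction, whose eigenvalue is negative. Thus $u$ is non-degenerate and has Morse index one.\hfill$\Box$

\end{document}
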